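# Fused Exclusion Processes at Fixed Asymmetry and the Directed Landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove KPZ universality for exclusion processes obtained by stochastic fusion, with every parameter held fixed as time tends to infinity. There are results in two regimes:

1. For every $q\in[0,1)$ and every sufficiently large spin $j$, the height function of ASEP$(q,j)$ converges to the directed landscape along an interval of characteristic speeds. In particular it has GUE Tracy–Widom fluctuations of order $t^{1/3}$.

2. For $q=0$, where the process is $K$-exclusion, the same holds for the particle positions near the front of the rarefaction fan, for every spin.

No exact formula or invariant measure of the fused process is used. The proof is an induction on scales, in which a local perturbation of the landscape is reduced to four moments and these are absorbed into the four scaling constants.

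## 1 Introduction

The asymmetric simple exclusion process (ASEP) has Tracy–Widom fluctuations [TW], and its full scaling limit is the directed landscape [DOV, ACH1]. Its higher spin version ASEP$(q,j)$, in which a site holds up to $m=2j$ particles, was introduced in [CGRS]. Kuan [K] showed that it arises from ASEP by stochastic fusion, and stated the expectation that a fused process has the same asymptotics as the original one.

Two obstacles make this hard to verify. For $1<m<\infty$ the process is not believed to be integrable, and it has no nontrivial translation invariant product measures [CGRS]. Corwin, Shen and Tsai [CST] proved convergence to the KPZ equation when $q\to1$ along with the scaling. For $q=0$, Seppäläinen [S] proved the hydrodynamic limit, with an unknown flux. To our knowledge, no limit law for the current fluctuations inside the rarefaction fan was known at any fixed $q$.

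We prove such a law. Start from the step initial condition, and let $N(y,T)$ be the number of particles to the right of $y$ at time $T$. For each $q\in[0,1)$ there is $\delta>0$ such that, whenever $\delta^{-1}m^{-2}\le v\le\delta$,
$$
\frac{JT-N(\lfloor vT\rfloor,T)}{\sigma T^{1/3}}\ \Longrightarrow\ \text{GUE Tracy–Widom}
$$
for some constants $J$ and $\sigma>0$. Theorem 5.1 gives the full statement, with convergence to the directed landscape and a polynomial rate. Theorem 5.3 treats every $m$ when $q=0$. The remaining speeds, and small spins with $q>0$, are not covered.

The general result behind these is Theorem 4.1. It says that a local growth model which is close to Brownian last passage percolation on a finite range of scales converges to the landscape. To prove it, suppose that the model is within $\varepsilon$ of the landscape up to some scale. We cut time into thin layers and linearize in the error of each layer. A layer matters only near the points where the profiles coming from the past and from the future almost touch. These profiles are locally Brownian to high precision, so the error acts as a perturbation of an absorbing boundary for planar Brownian motion. Only four moments of such a perturbation survive at large scales. The landscape has four scaling constants, and we choose them to cancel these moments. The error then improves to $\varepsilon^{1+c}$.

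We close by comparing this with earlier methods. Brownian last passage percolation arises from queues in heavy traffic [GW]. This gave universality in thin rectangles [BM, BS], where the approximation parameter must tend to zero with the system size. Quastel and Sarkar [QS] compare exclusion processes which share their invariant measures. The exchange of time layers, localized to sets of near-maximizers, comes from Dauvergne and Zhang [DZ], who compare two objects with the same one-source laws. Induction with running constants follows the renormalization of [BK]. The bootstrapping of tails is in the spirit of [GH]. Lemma 5.2 adapts the approximate variational formula for ASEP of [ACH2], using the label process of [BSe] and the $q$-exchangeability in [K].

Section 2 contains the background. Section 3 studies perturbations of the landscape, Section 4 proves the general theorem, and Section 5 applies it to the fused process.

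## 2 Background and Notations

### 2.1 ASEP$(q,m/2)$

Fix $q\in[0,1)$ and $m\ge1$. A configuration is a map $\eta:\mathbb Z\to\{0,\dots,m\}$. If $\eta(y)=k$ and $\eta(y+1)=k'$, a particle crosses the bond $y=(y,y+1)$ to the right and to the left at the respective rates
$$
\frac{(1-q^k)(1-q^{m-k'})}{(1-q^m)^2},\qquad q^{1+k+m-k'}\frac{(1-q^{m-k})(1-q^{k'})}{(1-q^m)^2}.
$$
This is the mirror image of the process in [K].

We couple all initial conditions. Each bond carries Poisson right arrows of rate $1$ and left arrows of rate $q$. Each arrow has independent marks $I,I'\in\{1,\dots,m\}$, with $\mathbb P(I=i)\propto q^{i-1}$ and $\mathbb P(I'=i)\propto q^{m-i}$. A right arrow moves a particle if $\eta(y)\ge I$ and $\eta(y+1)<I'$. A left arrow moves one if $\eta(y)<I$ and $\eta(y+1)\ge I'$.

A height function satisfies $N(y-1)-N(y)=\eta(y)$, and $N(y)$ changes by $\pm1$ at a right or left jump across $y$. The coupling is *locally monotone*: if $N\le N'$ at $y-1,y,y+1$, then an arrow at $y$ preserves this. Write $N(x,s;y,t)$ for the height at $(y,t)$ when the height at time $s$ is $m(x-\cdot)_+$.

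### 2.2 Kernel notation

A *kernel* is a random function $A:\mathbb R^2\to[-\infty,\infty)$, and a *profile* is a function $h:\mathbb R\to[-\infty,\infty)$. A profile is *supported* in an interval if it is bounded above, not identically $-\infty$, and equal to $-\infty$ outside the interval. Products have independent factors and are taken in the max-plus sense:
$$
(AB)(x,y)=\sup_z\,[A(x,z)+B(z,y)].
$$
The profiles $hA$, $Ag$ and the number $hAg$ are defined likewise. Put
$$
K_A(h,g)=\mathbb P(hAg\le0),\qquad d_R(A,B)=\sup_{h,g}|K_A(h,g)-K_B(h,g)|,
$$
where $h,g$ are supported in a common interval of length $R$.

Let $\|\xi\|=\inf\{a:\mathbb Ee^{|\xi|/a}\le2\}$. Constants $C,c>0$ may change from line to line, and those in exponents of powers are absolute. Given a small parameter $\varepsilon$, a quantity is *negligible* if it is $O(\varepsilon^k)$ for every $k$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Such bounds are always uniform in the deterministic profiles.

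### 2.3 The directed landscape

Let $\mathcal L$ be the directed landscape and $Q_t(x,y)=\mathcal L(x,0;y,t)$. We use the following facts.

**(L1)** [DOV] The landscape is the locally uniform scaling limit of Brownian last passage percolation. It has independent stationary increments, and $Q_sQ_t\overset d=Q_{s+t}$. It is invariant under $1{:}2{:}3$ scaling, translation, reflection and shear, and it satisfies the quadrangle inequality. The variable $Q_1(x,y)+(y-x)^2$ is GUE Tracy–Widom. The deviation from the parabola, the Hölder norms (of exponents below $1/2$ in space and $1/3$ in time) and the transversal deviation of geodesics have stretched exponential tails on unit boxes.

**(L2)** For large $\beta$, the restriction of $Q_1$ to the band $|y-x|\le\beta$ can be coupled with a kernel whose rows are $\beta^3$-dependent. The two agree on any given unit interval of rows except with probability $Ce^{-c\beta}$. This follows by restricting paths to strips before taking the limit; see [DDV, §3.1].

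**(L3)** If $I,J$ are intervals of length $\delta$, then $Q_1$ is *additive* on $I\times J$, meaning of the form $a(x)+b(y)$, except with probability $C\delta^{5/4}$. Indeed, otherwise two disjoint geodesics join $I$ to $J$, which has probability at most $\delta^{3/2-o(1)}$ [H, BGH].

**(L4)** Let $\mu$ be the law of two-sided Brownian motion of variance rate $2$, with Lebesgue measure for its value at $0$. If $h_0\sim\mu$ and $h_s=h_0Q_s$, then $(h_s)_{s\le t}$ and $(-h_{t-s})_{s\le t}$ have the same law. This is the limit [MQR, NQR] of the fact that the time reversal of stationary TASEP is TASEP in the opposite direction.

For $\theta\in\mathbb R^4$ define
$$
Q^\theta_t(x,y)=\theta_1t+\theta_2(y-x)+e^{\theta_3}Q_{e^{\theta_4}t}(x,y),\qquad |\theta|_t=t^{2/3}|\theta_1|+t^{1/3}|\theta_2|+|\theta_3|+|\theta_4|,
$$
and $|\theta|=|\theta|_1$.

### 2.4 Growth models

A *growth model* with integer constant $C_0$ is a field $G(x,s;y,t)\in[-\infty,\infty)$, indexed by integers with $s<t$, which has the following properties.

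**(G1)** $G(x,s;y,t)$ is a translation covariant function of i.i.d. variables $\omega(z,r)$, $z\in\mathbb Z$, $s<r\le t$.

**(G2)** For some $\xi$ with $\|\xi\|\le C_0$, we have $G(0,0;y,1)\le\xi+y-|y|/2$ for all $y$, and $G(0,0;y,1)\ge-\xi$ for $y\ge0$.

**(G3)** For $0<r<t$,
$$
\Big\|\sup_y\big|G(0,0;y,t)-\max_z[G(0,0;z,r)+G(z,r;y,t)]\big|\Big\|\le C_0t^{1/10}.
$$
The difference is read as $0$ when both terms are $-\infty$.

**(G4)** Let $v\in[\frac12,2]$, $|x|\le w$, $x_\pm=\lfloor\pm w\rfloor-C_0$ and $b_\pm\in\mathbb R$. Let $G'$ be built from a copy of $\omega$ which agrees with it where $|z-vr|\le w+C_0$. Consider the event that
$$
G'(x,0;z,r)\le b_\pm+G(x_\pm,0;z,r-1)\quad\text{whenever }1\le r\le t,\ |z-vr\mp w|\le C_0,
$$
where $G(x_\pm,0;z,0)=0$. There is $\xi$ with $\|\xi\|\le C_0(t+w)^{1/10}$ such that, on this event and for $|y-vt|\le w$,
$$
G'(x,0;y,t)\le\xi+\max\{G(x,0;y,t),\ b_-+G(x_-,0;y,t),\ b_++G(x_+,0;y,t)\}.
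$$

The last property is a comparison principle in a strip. The basic example is *Brownian last passage percolation*, in which $G(x,s;y,t)$ is the maximum of $\int_s^t dB_{\pi(r)}(r)$ over nondecreasing integer paths $\pi$ from $x$ to $y$, for independent standard Brownian motions $B_z$.

## 3 Local perturbations of the directed landscape

### 3.1 Smoothing

In this subsection $R\ge2$, and profiles are supported in an interval $I$ of length $R$.

**Lemma 3.1.** *The variable $M=hQ_1g$ has a density whose total variation, and hence supremum, is at most $R^C$. For $\lambda\ge1$ and $0\le a\le(R+\lambda)^{-C}$,*
$$
\mathbb P(M>r-a)\le2\,\mathbb P(M>r)+e^{-\lambda^2/2}.\tag{3.1}
$$

*Proof.* In Brownian last passage percolation, the analogue of $M$ is a convex increasing function of Gaussian increments. The inequalities of Ehrhard [E] and Harris therefore pass to the limit. By the first, $\mathbb P(M\le r)=\Phi(\zeta(r))$, where $\Phi$ is the normal distribution function and $\zeta$ is concave.

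Let $M_0=\sup[h(x)-(y-x)^2+g(y)]$. Then
$$
\exp(-(R+\lambda)^C)\le\mathbb P(M\le M_0-\lambda)\le Ce^{-c\lambda^3}.
$$
The upper bound uses one pair $(x,y)$. For the lower bound, cut $I^2$ into squares of side $(2\lambda)^{-C}$. On each square, $Q_1+(y-x)^2\le-\lambda$ with probability at least $e^{-C\lambda^3}$, by the Tracy–Widom tail and (L1). Now apply Harris' inequality.

These bounds give $\zeta'(r)\le\zeta(r)-\zeta(r-1)\le(R+|\zeta(r)|)^C$, which implies (3.1). Since $\zeta'$ is monotone, the variation of the density $\Phi'(\zeta)\zeta'$ is at most $2\int|\Phi''(\zeta)|\zeta'^2\,dr\le R^C$. ∎

**Lemma 3.2.** *If $h-\eta\le h'\le h+\eta$, then the restrictions of $hQ_1$ and $h'Q_1$ to $I$ are within $R^C\eta^c$ in total variation.*

*Proof.* The small parameter is $\eta$. We may assume $\log(1/\eta)\le R\le\eta^{-c}$. W.o.p. all geodesics below stay within $R$ of $I$, and we work in that enlarged interval.

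*Step 1: reduction to finitely many variables.* A cell is an interval of length $3\delta$ with endpoints in $\delta\mathbb Z$. Take five consecutive time layers of duration $u$. There are $O((R/\delta)^6)$ sequences of six cells. By (L3), the following fails with probability at most $(R/u)^C\delta^{1/4}$:
$$
\text{for all cells }I_0,\dots,I_5,\text{ the $j$th layer is additive on }I_{j-1}\times I_j\text{ for some }j.\tag{3.2}
$$
Apply this on $[\frac12,1]$ with $\delta=\delta_0$. The kernel of that time interval becomes a maximum of $k\le C(R/\delta_0)^2$ terms $g_i(x)+\tilde g_i(y)$. Condition on it. It remains to compare the vectors $M_i=hQ_{1/2}g_i$ and $M_i'=h'Q_{1/2}g_i$.

We use scales $\delta_0\gg u\gg\delta\gg w\gg\eta$. Put $\rho=R^Cw^{1/3}$ and $\rho'=R^C\rho$.

*Step 2: near-maximizers.* For $r\in[\frac18,\frac38]$, let $H_r$, $H_r'$ and $G_{i,r}$ be the profiles at time $r$ evolved forward from $h,h'$ and backward from $g_i$. Let
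$$
\mathcal N_i(r)=\{H_r+G_{i,r}\ge M_i-\rho'\}.
$$
If this set has diameter above $\delta$, then the maxima of $H_r+G_{i,r}$ over two nonadjacent intervals of a grid of mesh $\delta/4$ differ by at most $\rho'$. Condition on everything outside the layer $[r,r+\delta^2]$. By (L1) and (L2), these maxima are w.o.p. equal to independent variables. Lemma 3.1 then bounds the probability by $(R/\delta)^C\rho'$.

Let $x_i(r)$ be the leftmost maximizer of $H_r+G_{i,r}$. By the quadrangle inequality, the times at which $x_i=x_{i'}$ form an initial interval. By averaging, there is a deterministic $s\in[\frac15,\frac3{10}]$ such that, except with probability $Ck^2u$, none of these intervals ends in $[s-7u,s+7u]$.

Assume this. Assume also that each $\mathcal N_i$ has diameter at most $\delta$ at the times $s-ju$ and $s+w+ju$, $0\le j\le5$, and that (3.2) holds for both groups of five layers.

*Step 3: the layer $[s,s+w]$.* Let $S_i$ be the set where $H_s+G_{i,s+w}$ is within $\rho$ of its maximum. By (L1), w.o.p. the paths realizing $M_i$ and $M_i'$ enter and leave the layer in $S_i$, at points within distance $Rw^{2/3}$ of each other. Moreover, the geodesics from $h$ or $h'$ to $S_i$, and those from $S_i$ to $g_i$, stay in the sets $\mathcal N_i(r)$. Those from $h$ and $h'$ all cross one additive pair of cells. Hence $H_s'-H_s$ is a constant $d_i$ on $S_i$, with $|d_i|\le\eta$.

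Group the indices into classes by joining $i,i'$ when $S_i,S_{i'}$ are within the dependence range $R^3w^{2/3}$. For a joined pair, Hölder continuity gives $S_i\subset\mathcal N_{i'}(s)$. So $\mathcal N_i$ and $\mathcal N_{i'}$ meet at all earlier times, and they cross a common additive pair of cells. At the start of that layer, $x_i=x_{i'}$. By the choice of $s$, all indices in a class therefore have the same maximizer until time $s+7u$.

A class thus also shares an additive pair of cells after time $s+w$. Consequently there are a function $\hat G$ and constants $c_i$ with $G_{i,s+w}\ge\hat G+c_i$ for all $i$ in the class, with equality on $S_i$. It follows that the sets $S_i$ of a class coincide, and that on this set the functions $G_{i,s+w}$ differ by constants.

These conclusions about $S_i$, $H_s'-H_s$ and $G_{i,s+w}$ define an event determined outside the layer. Condition on the outside and suppose that the event occurs. Within a class, the $M_i$ differ by constants and $M_i'=M_i+d_i$. Different classes are independent up to negligible error, by (L2). Lemma 3.1 bounds the conditional distance by $k(R/w)^C\eta$.

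Altogether the distance is at most
$$
R^C\delta_0^{1/4}+Ck^2u+(R/u)^C\delta^{1/4}+k(R/\delta)^Cw^{1/3}+k(R/w)^C\eta.
$$
Take each of $u,\delta,w,\eta$ to be a large power of the preceding scale. ∎

**Lemma 3.3.** *For small $\theta$, we have $d_R(Q_1^\theta,Q_1)\le(R+\log(1/|\theta|))^C|\theta|$. Moreover, there is a finite list $\mathsf F(\theta)$ of probabilities $\mathbb P(Q_1^\theta(0,y)\le r)$, with $y\in\{0,\pm1\}$, which is smooth in $\theta$ and has injective derivative at $0$.*

*Proof.* The scale and the three locations of these Tracy–Widom laws are $e^{\theta_3+\theta_4/3}$ and $\theta_1+\theta_2y-e^{\theta_3-\theta_4}y^2$. This gives the second claim. The first claim for $\theta_1,\theta_2,\theta_3$ follows from a pathwise bound and Lemma 3.1.

For $\theta_4$, put $f(t)=K_{Q_t}(h,g)$. Suppose that $f$ is Hölder of exponent $\alpha$ with constant $R^C$ on compact ranges of $t$, for all $R,h,g$. This holds for $\alpha=0$. We have
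$$
f(t+2a)-2f(t+a)+f(t)=\mathbb E\psi(hQ_{t/2+a})-\mathbb E\psi(hQ_{t/2}),\qquad \psi=K_{Q_{t/2+a}}(\cdot,g)-K_{Q_{t/2}}(\cdot,g).
$$
Up to a negligible error we may restrict profiles to an interval of length $R'=3R+\log(1/a)$. Then $|\psi|\le R'^Ca^\alpha$. The profiles $hQ_{t/4+a}$ and $hQ_{t/4}$ can be coupled within $R'^Ca^{1/4}$ w.o.p. By Lemma 3.2, the second difference is at most $R^Ca^{\alpha+c}$.

Summing over dyadic multiples of $a$ improves the exponent to $\min(1,\alpha+c)$, where $c$ is chosen so that $\alpha+c\ne1$. After finitely many steps $f$ is Lipschitz. ∎

### 3.2 Regular laws

Let $D$ be a large integer; the small parameter is now $1/D$. A law is *regular* if it is the law of $fQ_s$, where $D^{-C}\le s\le1$ and $f$ has the law
$$
\mathcal Z^{-1}\exp\Big(-\lambda\sum_{i\le k}|f(x_i)-a_i|\Big)\mu(df),\qquad \lambda\ge1,\quad k,\ \lambda,\ |x_i|,\ \log\mathcal Z^{-1}\le D^C.\tag{3.3}
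$$

**Lemma 3.4.** *Let $h_0$ be supported in $[-D,D]$ and $1/D\le s\le1$. Up to negligible total variation, the law of $h_0Q_s$ on $[-D,D]$ is a signed mixture of regular laws, of total absolute mass at most $2$.*

*Proof.* Normalize $\sup h_0=0$. Put $\tau=D^{-10}$ and $I_j=[-2D+j,2D-j]$. Let $\mathsf S$ be the Markov operator which applies $Q_\tau$ to a profile on $I_j$ and restricts the result to $I_{j+1}$. Let $\mathsf J$ replace a profile $h$ on $I_j$ by a sample of (3.3), with $x_i$ a grid in $I_j$ and $a_i=h(x_i)$.

Suppose that $h$ has Hölder norm at most $D^C$. Take the mesh and then $1/\lambda$ to be large negative powers of $D$. The sample is then w.o.p. within any prescribed negative power of $D$ of $h$. By Lemma 3.2, we can arrange that $\delta_h(1-\mathsf J)\mathsf S$ has absolute mass at most $1/2$.

If $\pi$ is the law of $h_0Q_{s-D\tau}$ on $I_0$, then
$$
\pi\mathsf S^D=\sum_{j<D}\pi\big((1-\mathsf J)\mathsf S\big)^j\,\mathsf J\mathsf S^{D-j}+\pi\big((1-\mathsf J)\mathsf S\big)^D.
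$$
W.o.p. the first profile is bounded by $D^4$, and each operation raises the supremum norm by at most $1$. For such profiles, maximizers lie within distance $1$ of the endpoint. So $\mathsf S$ agrees with the unrestricted evolution, and its output has the required Hölder norm. Discard the exceptional profiles at each step. The $j$th term is then a mixture of regular laws of mass at most $2^{-j}$, and the last term is negligible. ∎

### 3.3 Four moments

Let $t=D^{-C_1}$, where $C_1$ is large, and let $s,s'\in[1/D,1]$. Let $h_0,g_0$ be supported in $[-D/10,D/10]$. Put
$$
h=h_0Q_s,\qquad h^+=hQ_t,\qquad g=Q_{s'}g_0,\qquad U=h^++g,\qquad V=h^+-g.
$$
Rescale so that the layer $Q_t$ has duration $1$, and set $W=t^{-2/3}$ and $\mathcal W=[-DW/2,DW/2]$.

A *local observable of size $e$* is a function $O$ of the restriction of $(h,h^+,g)$ to $[-D,D]$ with three properties. It is bounded by $e$. It vanishes unless $\min_{[-1,1]}|U|\le D$. It is unchanged when a constant is added to $h,h^+$ and subtracted from $g$. Let $O_x$ be its translate to $x$, and put
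$$
Y_x=O_x\,\mathbf 1\{U\le0\text{ on }\mathcal W\setminus(x-D,x+D)\},\qquad \langle O\rangle_{s,s'}=\mathbb E\int_{|x|\le DW/4}Y_x\,dx.
$$

To define the moments of $O$, give $h$ and $g$ the law $\mu\otimes\mu$. Then $U,V$ are independent Brownian motions of rate $4$. Give $U(0)$ Lebesgue measure and fix $V(0)$. Let $\mathfrak m$ be the image of this measure, weighted by $O\mathbf 1\{U(\pm D)\le0\}$, under
$$
(u_-,u_+,z)=\big(U(-D),\,U(D),\,V(D)-V(-D)\big).
$$
Define
$$
\Gamma(O)=\int u_-u_+\,\big(1,\ z,\ z^2,\ u_-^2+u_+^2\big)\,d\mathfrak m\in\mathbb R^4.
$$

**Proposition 3.5.** *If $\Gamma(O)=0$, then $|\langle O\rangle_{s,s'}|\le eD^Ct^{4/3}$, with $C$ independent of $C_1$.*

*Proof.* *Step 1: a fifth moment.* Let $O^{(a)}$ be the indicator that $U(a)\ge-1$ and $U\le0$ on $[-D,D]$. The variables $Y_x$ for $a=0$ and $a=1$ are translates of each other. W.o.p. they vanish near the ends of the range of integration, so $\langle O^{(1)}-O^{(0)}\rangle$ is negligible.

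For Brownian motion of rate $4$ killed at $0$, the functions $u$ and $u^3-12yu$ are martingales in the time $y$. It follows that $O^{(1)}-O^{(0)}$ has $\Gamma=0$ and $\int u_-u_+(u_-^2-u_+^2)\,d\mathfrak m=8$. Subtract a multiple of it, of size at most $eD^C$. We may then assume that $\mathfrak m$ annihilates $u_-u_+$ times each of $1,z,z^2,u_-^2,u_+^2$.

*Step 2: the density.* By Lemma 3.4, we may assume that $h$ and $g$ have regular laws. By (L4), the pair $(h^+,g)$ then has a density $F$ with respect to a measure $\mathbb M$, under which the pair has law $\mu\otimes\mu$ and is independent of the time-reversed landscapes. The density is a product of two factors of the form
$$
\mathcal Z^{-1}\exp\Big(-\lambda W^{-1/2}\sum_i\big|\max_y\,(Z_i(y)-f(y))-a_i\big|\Big),\qquad f\in\{h^+,g\}.
$$
Here the $Z_i$ are point-to-line profiles of the reversed landscapes. Also $h=-((-h^+)Q^*_1)$, where $Q_1^*$ is the reversed layer.

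Let $F_d$ be obtained from $F$ by restricting each maximum to $|y-x|\ge d$. Let $E_{x,d}$ be the event that one of the unrestricted maximizers lies in $[x-d,x+d]$. These maximizers are almost surely unique, so
$$
\int\mathbf 1_{E_{x,d}}\,dx\le D^Cd.\tag{3.4}
$$

Let $\Omega$ be the event that, on $\mathcal W$, all increments of $h^+,g,Z_i$ over a distance $d\ge1$ are at most $D^C\sqrt d$. The integrals of $F$ and $F_d$ over $h^+(0),g(0)$ are at most $\exp(D^C)$. So if the exponent in $\Omega$ is large, $\Omega^c$ contributes negligibly to everything below. Put $W_1=W/D^C$, with a large exponent. On $\Omega$,
$$
|F-F_d|\le D^C(d/W)^{1/2}\,F\,\mathbf 1_{E_{x,d}}\le F/2\qquad(1\le d\le W_1).\tag{3.5}
$$

*Step 3: contact probabilities.* Let $B_{x,d}$ be the event that $|U(x)|\le D^C\sqrt d$ and $U\le0$ on $\mathcal W\setminus(x-d,x+d)$. We claim that, for $d\le W_1/2$,
$$
\mathbb M(F;B_{x,d})\le D^C(d/W)^{3/2},\qquad \int\mathbb M(F;B_{x,d}\cap E_{x,d})\,dx\le D^Cd\,(d/W)^{3/2}.\tag{3.6}
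$$
By (3.5) we may replace $F$ by $F_{W_1}$. Using $\Omega$, we may include in $B_{x,d}$ the bounds $|U(x\pm d)|\le D^C\sqrt d$ and $|U(x\pm W_1)|\le D^C\sqrt{W_1}$.

Condition on the reversed landscapes, on both profiles outside $[x-W_1,x+W_1]$, and on $h^+$ in $[x-d,x+d]$. The conditional probability of $B_{x,d}$ is at most $D^C(d/W)^{3/2}$. One factor $(d/W)^{1/2}$ comes from the value of $g(x)$. The other two come from the ballot estimate for the bridges on the two sides.

Now consider a maximizer of $Z_i-h^+$, and condition also on $g$. The event that it lies in $[x-d,x+d]$ is increasing in the two remaining bridges of $h^+$, while $B_{x,d}$ is decreasing. Brownian bridges are positively associated, so these events are negatively correlated. The first event does not involve $g$, so we can integrate over $g$ and use the preceding bound. Maximizers of $Z_i-g$ are treated symmetrically. Since $F\,d\mathbb M$ is a probability measure, (3.4) gives (3.6).

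*Step 4: decay of the observable.* Let $d_0=D^C$, with a large exponent. By (L2), we may replace $Q_1^*$ by a banded, finitely dependent kernel, so that its rows near $[x-D,x+D]$ are independent of $F_{d_0}$. The error is negligible, as for $\Omega$.

For $d\ge d_0$, let $Y_{x,d}$ be the conditional $\mathbb M$-expectation of $Y_x$ given $h^+,g$ outside $(x-d,x+d)$. Let $p$ be the heat kernel of rate $4$, and $p^0(a,b)=p(a-b)-p(a+b)$ the killed kernel. Write $a=U(x-d)$, $b=U(x+d)$, $z'=V(x+d)-V(x-d)$ and $d'=d-D$. Then $Y_{x,d}$ is the indicator that $U\le0$ on $\mathcal W\setminus(x-d,x+d)$, multiplied by
$$
\frac{\int p^0_{d'}(a,u_-)\,p^0_{d'}(u_+,b)\,p_{2d'}(z'-z)\,d\mathfrak m}{p_{2d}(b-a)\,p_{2d}(z')}.
$$

The integrand is odd in $u_-$ and in $u_+$. By Step 1, $\mathfrak m$ annihilates its Taylor polynomial of degree four in $(u_-,u_+,z)$. Its fifth derivatives are of order $d^{-4}$, and the denominator is of order $d^{-1}$. The Gaussian factors are favorable, since $(a-b)^2\le2(a^2+b^2)$. Finally, $|\mathfrak m|$ has mass at most $eD^C$ and Gaussian tails on the scale $D$. Hence, on $\Omega$ and up to terms which contribute negligibly,
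$$
|Y_{x,d}|\le eD^Cd^{-3}\,\mathbf 1_{B_{x,d}}.\tag{3.7}
$$

*Step 5: summation.* Let $d$ run over $d_0,2d_0,\dots,d_1/2$, where $W_1/4<d_1\le W_1/2$. By the tower property,
$$
\mathbb M(Y_xF)=\mathbb M\big(Y_x(F-F_{d_0})\big)+\sum_d\mathbb M\big(Y_{x,d}(F_d-F_{2d})\big)+\mathbb M(Y_{x,d_1}F_{d_1}).
$$
Integrate over $x$ and use (3.5)–(3.7). Each term of the sum is at most
$$
eD^C\,d^{-3}\,(d/W)^{1/2}\,d\,(d/W)^{3/2}=eD^CW^{-2}.
$$
The first term obeys the same bound because $d_0=D^C$. The last is at most $eD^CW^{-3}\cdot DW$. Since $W^{-2}=t^{4/3}$, the proof is complete. ∎

## 4 A stability theorem

For a growth model $G$ and a speed $v$, define for real $x,y$
$$
L(x,s;y,t)=G(\lfloor2x+vs\rfloor,s;\lfloor2y+vt\rfloor,t)-(1+v)(t-s)-2(y-x),\qquad L_t=L(\cdot,0;\cdot,t).
$$

**Theorem 4.1.** *Let $G_n$ be growth models with a common constant $C_0$, which converge to Brownian last passage percolation in finite-dimensional distributions. Let $v_n\to1$. For every sufficiently large $n$ there is $\theta\in\mathbb R^4$ such that the kernels of $(G_n,v_n)$ satisfy*
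$$
d_{Rt^{2/3}}(L_t,Q^\theta_t)\le t^{-c}
$$
*for each fixed $R$ and all large $t$. Here $c>0$ is absolute.*

Note that $n$ is fixed as $t\to\infty$.

### 4.1 One renormalization step

Let $\varepsilon$ be small, $\ell=\log(1/\varepsilon)$ and $R=\ell^{A_0}$, where $A_0$ is fixed in Lemma 4.4. Write $a\lesssim b$ for $a\le R^Cb$. Let $C_*$ be a large absolute constant.

We consider kernels $P$ indexed by the subintervals of $[0,1]$, independent over disjoint intervals. Their laws $P_u$ depend, up to translation, only on the duration $u$, and are invariant under a lattice of translations. This lattice has mesh at most $\varepsilon^{C_*}$. Times may also be confined to such a lattice, and we ignore the resulting rounding.

Put $S=\varepsilon^{-1/2}$. Let $\varphi(a)=a^2$ for $|a|\le S$, and $\varphi(a)=2S|a|-S^2$ otherwise. We assume that (P1)–(P3) hold w.o.p. for $|x|\le1/\varepsilon$, and that (P4) holds.

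**(P1)** The kernel of an interval is within $\varepsilon^{C_*}$ of the product of the kernels of two subintervals which partition it.

**(P2)** For $u\ge\varepsilon^2$,
$$
-\ell^3u^{1/3}-(1+\ell^{-1})\frac{(y-x)^2}u\ \le\ P_u(x,y)\ \le\ \ell^3u^{1/3}-(1-\ell^{-1})\,u\,\varphi\Big(\frac{y-x}u\Big).
$$
The lower bound is required only for $|y-x|\le Su$.

**(P3)** For $u\ge\varepsilon$, on the band $|y-x|\le\ell^5u^{2/3}$, the kernel $P_u$ is within $\varepsilon^{C_*}$ of a kernel with $\ell^{16}u^{2/3}$-dependent rows and columns.

**(P4)** $d_{Ru^{2/3}}(P_u,Q_u)\lesssim\varepsilon$ for $\varepsilon\le u\le1/2$.

By (L1), (L2) and Lemma 3.3, these hold for $P=Q^\vartheta$ whenever $|\vartheta|\lesssim\varepsilon$.

**Proposition 4.2.** *There is an absolute $c_2>0$ such that, for small $\varepsilon$, some $\vartheta$ with $|\vartheta|\lesssim\varepsilon$ satisfies*
$$
d_{5R}(P_u,Q_u^\vartheta)\le\varepsilon^{1+c_2}\qquad\text{for all }u\in[\tfrac12,1].
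$$

A *block* is a kernel $P_u$ or $Q_u$ with $u\ge\varepsilon$. A *hybrid* is a product of boundedly many blocks. We use two conventions.

First, profiles are restricted to a window $[-CR,CR]$. By (P2), intermediate maximizers lie w.o.p. in a window of the same form.

Second, we suppress errors of height $\varepsilon^{C_*}$. Such an error is bracketed by shifting a profile by a constant. Each probability below either involves a $Q$ block or is compared with one that does. So Lemma 3.1 bounds the effect of the shift by $\varepsilon^3$ when $C_*$ is large.

Call $g$ *flat at scale $u$* if $|g(x)-g(x')|\le\ell^4u^{1/3}$ whenever $|x-x'|\le u^{2/3}$. In that case (P2) shows that, w.o.p., the maximum in $P_ug$ is attained in the band of (P3), and
$$
|P_ug-g|\le\rho/2,\qquad\rho:=\ell^9u^{1/3}.\tag{4.1}
$$

**Lemma 4.3.** *If $B$ is a hybrid of duration $u_1$ and $\varepsilon\le u\le(u_1/R)^5$, then w.o.p. $Bg_0$ and $h_0B$ are flat at scale $u$.*

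*Proof.* By convexity of $\varphi$, hybrids satisfy (P2) with $C\ell^3$ in place of $\ell^3$. Fix $x,y$ in the window. Take times $u_k\approx2^{-k}u_1$, at distance at least $\varepsilon^2$ from the interior block boundaries. Let $x_0=y$, and let $x_{k+1}$ be an optimal point at time $u_{k+1}$ between $(x,0)$ and $(x_k,u_k)$. Put $z_k=|x_k-x|u_k^{-2/3}$.

Comparison with the straight line shows that $x_{k+1}$ is within $C(\ell^{3/2}+\ell^{-1/2}z_k)u_k^{2/3}$ of the midpoint. Thus
$$
z_{k+1}\le2^{-1/4}z_k+C\ell^{3/2}.
$$
Since $z_0\le CRu_1^{-2/3}$, all slopes stay well below $S$, and $z_k\le C\ell^{3/2}$ when $u_k\approx u$. Joining $x'$ to this point gives $B(x',y)\ge B(x,y)-C\ell^3u^{1/3}$. The other variable is treated in the same way. ∎

The *clusters* of $(h,g)$ at scale $u$ are the components of the $\ell^{16}u^{2/3}$-neighborhood of $\{h+g\ge-\rho\}$.

**Lemma 4.4.** *Let $h$ be a profile and $g=Bg_0$. Suppose that the hybrid $B$ has duration $u_1$ and begins with a block of duration at least $Ru$, where $\varepsilon\le u\le(u_1/R)^7$.*

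*(a) W.o.p., either $\sup(h+g)>\rho$ or the clusters have total length at most $Ru^{2/3}$.*

*(b) W.o.p., $|K_{P_u}(h,g)-K_{Q_u}(h,g)|\lesssim\varepsilon\,\mathbf 1\{|\sup(h+g)|\le\rho\}+\varepsilon^3$.*

*(c) If $u_1\ge1/5$, then $\mathbb E|K_{P_u}(h,g)-K_{Q_u}(h,g)|\lesssim\varepsilon u^{1/3}$.*

*The same holds with the two sides exchanged.*

*Proof.* (a) Write $g=B'g'$, where $B'$ is a block of duration $u'=\ell^Cu$. Condition on $g'$, which is flat at scale $u'$. Cut the window into intervals $J$ of length $u'^{2/3}$, and let $M_J=\sup_J(h+g)$.

By (P3), the $M_J$ split into $\ell^{17}$ classes of independent variables. Each $M_J$ involves $B'$ only on an interval of length $3\ell^5u'^{2/3}$. If the exponent in $u'$ is large, (3.1) and (P4) give
$$
\mathbb P(M_J>-2\rho)\le2\,\mathbb P(M_J>2\rho)+R^C\varepsilon.
$$
If $\sum_J\mathbb P(M_J>2\rho)\ge\ell^{19}$, then $\sup(h+g)>\rho$ w.o.p. Otherwise $\sum_J\mathbb P(M_J>-2\rho)\le3\ell^{19}$, since there are $\lesssim\varepsilon^{-2/3}$ intervals. By Chernoff's bound, w.o.p. at most $\ell^{20}$ of them meet $\{h+g\ge-\rho\}$. The exponent in $u'$ does not depend on $A_0$, and we now fix $A_0$ large enough for (a).

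(b) If $|\sup(h+g)|>\rho$, then (4.1) determines both probabilities up to negligible errors. Otherwise (4.1) and (P3) give, with our conventions,
$$
K_{P_u}(h,g)=\prod_{\text{clusters }I}K_{P_u}(h|_I,g|_I),\tag{4.2}
$$
and likewise for $Q_u$. Apply (a) and (P4).

(c) Some block of $B$ contains a layer of duration $R^{-8}$ which is followed by a hybrid of duration at least $1/20$. Condition on everything outside this layer. The profile after it is flat. So $\sup(h+g)$ is a maximum of $\lesssim1$ variables, to each of which (P4) and Lemma 3.1 apply. Hence $\mathbb P(|\sup(h+g)|\le\rho)\lesssim\rho+\varepsilon$. ∎

**Lemma 4.5.** *There is $c_1>0$ with the following property. For $\varepsilon^{c_1}\le s\le1$, the profiles $hP_s$ and $hQ_s$ can be coupled to be within $\varepsilon^{c_1}$ on the window, except with probability $\varepsilon^{c_1}$.*

*Proof.* Let $\psi$ be a function of the values $M_i$ of the profile at $k$ points, with partial derivatives of orders at most four bounded by $1$. Exchange $P$ for $Q$ in successive layers of duration $u\approx\varepsilon^{1/2}$. In each exchange the longer side satisfies the hypothesis of Lemma 4.4.

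Condition on both sides, and expand $\psi$ to third order around the values $M_i^0$ obtained by deleting the layer. By (4.1), the remainder is $O(k^4\rho^4)$. The moments of order at most three are integrals of joint distribution functions of at most three of the $M_i$. Each such function is a value of $K$ with a finitely supported terminal profile. By Lemma 4.4(b) and Fubini's theorem, the moments for $P_u$ and $Q_u$ differ in mean by $\lesssim\varepsilon$.

The total error is $\lesssim k^4(u^{1/3}+\varepsilon/u)$, hence at most $k^4\varepsilon^{1/7}$. Apply this to indicators mollified at scale $\eta$. The Prokhorov distance of the two vectors, in the maximum norm, is at most $C\eta+Ck^4\eta^{-4}\varepsilon^{1/7}$. Take $\eta$ and the mesh of the points to be small powers of $\varepsilon$, and use Lemma 4.3 between the points. ∎

*Proof of Proposition 4.2.* Put $\tau=\varepsilon^{c}$, with $c$ small compared with $c_1$. Put $t=\tau^{1/20}$ and $D=t^{-1/C_1}$. Fix $u\in[\frac12,1]$ and profiles $h_0,g_0$ supported in $[-3R,3R]$, and write $K_A$ for $K_A(h_0,g_0)$.

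*Step 1: linearization.* Cut $[0,u]$ into two end layers with durations in $[1/D,2/D]$ and layers of duration $t$ between them. By Lemma 4.4(c), replacing the end layers by $Q$ costs $\lesssim\varepsilon D^{-1/3}$.

Replace the other layers one at a time, starting from the last. The layer $[s,s+t]$ contributes
$$
\mathbb E\psi(h_0Q_{s_0}P_{s-s_0}),\qquad\psi(h)=K_{P_tQ_{s'}}(h,g_0)-K_{Q_tQ_{s'}}(h,g_0).
$$
Here $s_0$ is the duration of the first end layer and $s'=u-s-t$. Lemma 4.4(b) gives $|\psi|\lesssim\varepsilon$.

We claim that $P_{s-s_0}$ may be replaced here by $Q_{s-s_0}$. First replace its final part, of duration $\tau$, in each of the two terms of $\psi$. This costs $\lesssim\varepsilon\tau^{1/3}$, by Lemma 4.4(c) applied to the longer side. Then replace the rest. By Lemmas 4.5 and 3.2, this changes the law of the argument of $\psi$ by $\lesssim\tau^{-C}\varepsilon^{c'}$ in total variation, with $c'>0$ independent of $\tau$.

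The two costs add up to at most $\varepsilon\tau^{1/4}$. There are at most $1/t$ layers, so
$$
K_{P_u}-K_{Q_u}=\sum_s\big(K_{Q_sP_tQ_{s'}}-K_{Q_sQ_tQ_{s'}}\big)+O(\varepsilon^{1+c}).\tag{4.3}
$$

*Step 2: the observable.* Use the notation and units of Section 3.3. Translating the layer $P_t$ by less than its lattice mesh changes a term of (4.3) by $O(\varepsilon^3)$, because $h$ and $g$ are Hölder continuous. So we may average over all translates. For a cluster $I$, let $\Delta_I$ be the average of $K_{P_t}(h|_I,g|_I)-K_{Q_t}(h|_I,g|_I)$.

On the event $\sup(h+g)\le\rho$, formula (4.2) and Lemma 4.4(a) turn the averaged difference into
$$
\sum_I\Delta_I\prod_{I'\ne I}K_{Q_t}(h|_{I'},g|_{I'})+O(R^C\varepsilon^2).
$$
Up to a negligible error, the product is the conditional probability, given $h$ and $g$, that $U\le0$ outside $I$.

Define $O^P=\Delta_I/|I|$ when the following hold: $0$ lies in a cluster $I$ with $|I|\le R$ and $\sup_I(h+g)\le\rho$; $|U(0)|\le D$; and $U\le0$ on $[-D,D]\setminus I$. Otherwise put $O^P=0$. This is a local observable of size $\lesssim\varepsilon$, and it does not depend on $s,u,h_0,g_0$. By (4.1), the event $\sup(h+g)>\rho$ contributes negligibly to $\langle O^P\rangle$. Thus (4.3) becomes
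$$
K_{P_u}-K_{Q_u}=\sum_s\langle O^P\rangle_{s,s'}+O(\varepsilon^{1+c}).
$$

This formula also holds for $P=Q^\vartheta$, whose observable we call $O^\vartheta$. For boundedly many families $P^i$ and bounded coefficients $a_i$, Proposition 3.5 now gives
$$
\sum_ia_i\Gamma(O^{P^i})=0\quad\Longrightarrow\quad\sum_ia_i\big(K_{P^i_u}-K_{Q_u}\big)=O\big(\varepsilon D^Ct^{1/3}+\varepsilon^{1+c}\big).\tag{4.4}
$$
For large $C_1$, the right side is $O(\varepsilon^{1+c})$.

*Step 3: matching the moments.* Exchanging $R^8$ layers gives $|K_{P_1}-K_{Q_1}|\le R^{C_2}\varepsilon$ for some $C_2$. On the sphere $|\vartheta|=R^{C_2+1}\varepsilon$, consider the continuous maps
$$
\Psi_\lambda(\vartheta)=\Gamma(O^\vartheta)-\lambda\Gamma(O^P)-(1-\lambda)\Gamma(O^{-\vartheta}),\qquad0\le\lambda\le1.
$$
Suppose that $\Psi_\lambda(\vartheta)=0$. Apply (4.4) with $u=1$ to the list $\mathsf F$ of Lemma 3.3. This gives $(2-\lambda)|\mathsf F'(0)\vartheta|\le CR^{C_2}\varepsilon$, contradicting the injectivity of $\mathsf F'(0)$.

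So the maps $\Psi_\lambda$ do not vanish on the sphere. The map $\Psi_0$ is odd, so it has odd degree by Borsuk's theorem. Hence $\Psi_1$ has a zero $\vartheta$ inside the ball. For this $\vartheta$, (4.4) is the proposition. ∎

### 4.2 Tails

A *frame* is a triple $(a,b,p)$ of small numbers. In a frame, put
$$
\bar L_t(x,y)=t^{-1/3}\big[L_t(t^{2/3}x,\,t^{2/3}y+at)-bt\big]-pt^{1/3}(y-x),
$$
$$
X_t(j)=\sup_{x\in[j,j+1],\ y}\big(\bar L_t(x,y)+|y-x|\big)_++\sup_{x\in[j,j+1],\ |y-x|\le1}\big(-\bar L_t(x,y)\big)_+.
$$

**Lemma 4.6.** *There are $t_0,\Lambda_0$, depending only on $C_0$, with the following property. Let $\Lambda\ge\Lambda_0$, and suppose that for $t_0\le t\le T$ and all $x$,*
$$
\begin{aligned}
\mathbb P\big(\bar L_t(x,x+z)+|z|>\Lambda^{1/4}\big)&\le\Lambda^{-20}&&(|z|\le\Lambda^3),\\
\mathbb P\big(\bar L_t(x,x+z)<-\Lambda^{1/4}\big)&\le\Lambda^{-20}&&(|z|\le2).
\end{aligned}\tag{4.5}
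$$
*Then $\|X_t(j)\|\le\Lambda$ for $t_0\le t\le3T$ and all $j$.*

*Proof.* Place the starting interval at the origin. Cut $[0,t]$ into $n$ nearly equal layers of length at least $t_0$, with variables $X^{(i)}(j)$. The variables
$$
Y_i=\sup_{j\in\mathbb Z}\big(X^{(i)}(j)-|j|/(8n)\big)
$$
are independent. A path must travel in order to reach the interval $j$, so the linear penalties in the $X^{(i)}$ absorb the terms $|j|/(8n)$. By (G3),
$$
\bar L_t(x,y)\le\mathcal E-\tfrac12n^{1/3}|y-x|,\qquad\bar L_t(x,y)\ge-\mathcal E\quad\text{if }|y-x|\le1,\tag{4.6}
$$
where $\mathcal E=2n^{-1/3}\sum_iY_i+\xi$ and $\|\xi\|\le C(n^{1/3}+nt^{-1/5})$. The same argument with unit layers and (G2) gives $\|X_t\|\le Ct^2$ for $t\ge t_0$. This proves the lemma for $t\le2t_0\lceil\Lambda^{1/4}\rceil$. We continue by induction.

We first show that if the conclusion holds up to some $t\le T/2$, then
$$
\mathbb P(X_t>3\Lambda^{1/4})\le\Lambda^{-4}.\tag{4.7}
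$$
The region $|y-x|\ge\Lambda^2$ is controlled by (4.6) with $n=64$, or by (G2) for bounded $t$. If $t\le\Lambda^6t_0$, the remaining region contains $O(\Lambda^{10})$ lattice pairs, and (4.5) applies.

Otherwise let $t'=\lfloor t/\Lambda^6\rfloor$. Join the endpoints to grids of mesh $t'^{2/3}$. For the upper bound use grids at the times $-t'$ and $t+t'$, and for the lower bound use the times $t'$ and $t-t'$. Each connection costs at most $\Lambda^{-2}$ times a copy of $X_{t'}$. There are $O(\Lambda^{10})$ pairs of grid points, so (G3) and (4.5) give (4.7).

Now take $n=\lceil\Lambda^{1/4}\rceil$ in (4.6). By induction, $\|Y_i\|\le\alpha:=C\Lambda\log\Lambda$, and (4.7) gives $\mathbb P(Y_i>3\Lambda^{1/4})\le1/\Lambda$. By the Cauchy–Schwarz inequality,
$$
\mathbb E\exp\big(Y_i\mathbf 1\{Y_i>3\Lambda^{1/4}\}/(2\alpha)\big)\le1+(2/\Lambda)^{1/2}.
$$
Hence $\|\sum_iY_i\|\le Cn\Lambda^{1/4}+2\alpha$, and $\|X_t\|\le C\Lambda^{11/12}\log\Lambda\le\Lambda$. ∎

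### 4.3 Proof of Theorem 4.1

We use two properties of Brownian last passage percolation, with $v=1$ and the zero frame.

First, $\bar L_t\to Q_1$ locally uniformly in law [DOV, Theorem 1.5]. Our time slices differ from those of [DOV] by $O(t^{-1/3})$ in rescaled time, which is harmless since the convergence is uniform in all four variables.

Second, for $t\ge t_0$,
$$
\mathbb P\big(\bar L_t(x,x+z)+2|z|>r\big)\le Ce^{-r/C}\ \ \text{for all }z,\qquad\mathbb P\big(\bar L_t(x,x+z)<-r\big)\le Ce^{-r/C}\ \ \text{for }|z|\le3.\tag{4.8}
$$
Indeed, $G(0,0;y,t)/\sqrt t$ has the law of the top eigenvalue of a GUE matrix of size $y+1$ [B]. Apply [LR] when $y\ge t/4$, and Gaussian concentration when $y<t/4$.

*The induction.* Let $\kappa>0$ be a small absolute constant, and fix $\Lambda$ large. Let $T_0,T_1$ be powers of two. Put $\varepsilon_T=(T/T_1)^{-\kappa}$ and $R_T=\log^{A_0}(1/\varepsilon_T)$. We show that for each dyadic $T\ge T_1T_0$ there is $\theta^T$ with
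$$
d_{2R_Tt^{2/3}}(L_t,Q_t^{\theta^T})\le\varepsilon_T\quad(T/2\le t\le T),\qquad|\theta^T-\theta^{T/2}|_T\le C\varepsilon_T.\tag{4.9}
$$

Choose $T_0$ large, then $T_1$, and then $n$. By the first property and Lemma 3.1, (4.9) holds with $\theta^T=0$ for $T\le T_1T_0^2$. By (4.8), the bounds (4.5) hold for $t_0\le t\le T_1T_0$, in every frame for which $t^{1/3}(|a|+|p|)+t^{2/3}|b|$ is small. The estimates below do not depend on $T_1$ or $n$, so this order of choices is legitimate.

Let $T>T_1T_0^2$, and assume (4.9) at the smaller scales. Put $\theta=\theta^{T/2}$ and $\varepsilon=\varepsilon_T^{1-2\kappa}$. Let $P_u$ be $L_{uT}$, written in the units which turn $Q^\theta_{uT}$ into $Q_u$. We check the hypotheses of Proposition 4.2.

*(P1).* We have $T\ge\varepsilon^{-1/\kappa}$. So for small $\kappa$ the meshes are fine enough, and (P1) follows from (G3).

*(P4).* Summing (4.9) gives $|\theta-\theta^{T'}|_{T'}\le C\varepsilon_{T'}$ for $T'<T$. If $T'\ge\varepsilon T$, then $\varepsilon_{T'}\le\varepsilon$. Apply Lemma 3.3.

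*(P2).* Take a rescaled speed $\alpha$ with $|\alpha|\le S$, and the frame tangent to the parabola of $Q^\theta$ at this speed. At scale $t$, this frame is sheared by the amount $|\alpha|(t/T)^{1/3}$. We claim that (4.5) holds for every $t\le T/2$ at which this amount is at most $\ell^2$.

For $t\le\varepsilon^2T$ the shear is $o(1)$. The claim then follows from the initial choices when $t\le T_1T_0$, and from (4.9) and the Tracy–Widom tails otherwise. For $t>\varepsilon^2T$ the window in (4.9) is much longer than $\ell^2$, and the same argument applies.

Now cut a duration $u$ into $k=1+\lfloor u|\alpha|^3\ell^{-6}\rfloor$ layers, to which Lemma 4.6 applies. By (4.6), w.o.p. $P_u$ lies below the tangent line, and agrees with it near the point of tangency, up to the error
$$
C\ell^2k^{2/3}u^{1/3}\le C\ell^2u^{1/3}+Cu\alpha^2/\ell^2.
$$
A union bound over polynomially many speeds and starting intervals gives (P2).

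*(P3).* Work in the frame with $\alpha=0$, in units of the duration $t=uT$. Around each unit interval of rows, take a strip of half-width $\ell^{15}$, and resample the noise outside it independently. The resulting rows are finitely dependent. We compare them with the original rows using (G4).

Along either side of the strip, the passage value between any two times can be split into dyadic pieces and boundedly many unit steps. By Lemma 4.6, w.o.p. every piece of length $2^{-i}t$ is at least $-2^{-i/3}(\ell^2+C\Lambda i)$. With (G2) and (G3), all these passage values are at least $-\ell^3$.

By continuing along the side to a fixed later time, it follows that all passage values from the rows to the sides are at most $2\ell^3$. So the event in (G4) holds w.o.p. with barriers $b_\pm$ of rescaled height $\ell^4$.

On the band, the barrier terms are at most $2\ell^4-\ell^{15}/2$, while the kernel is at least $-2\ell^{10}$. Hence $G'\le G+\xi$ there. The reverse inequality follows by symmetry, and (P3) is proved.

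*Conclusion.* Proposition 4.2 gives $\theta^T$ with error $\varepsilon^{1+c_2}$. For small $\kappa$, this error is at most $\varepsilon_T$, and the window $5R$ contains the one required in (4.9). Both $\theta^T$ and $\theta^{T/2}$ approximate $L_{T/2}$, so the second part of Lemma 3.3 gives the remaining bound in (4.9).

The parameters therefore converge to some $\theta^\infty$, with $|\theta^\infty-\theta^T|_T\le C\varepsilon_T$. Lemma 3.3 completes the proof. ∎

## 5 Convergence of the fused process

### 5.1 Large spin

**Theorem 5.1.** *For every $q\in[0,1)$ there is $\delta>0$ with the following property. Let $m\ge1$ and $\delta^{-1}m^{-2}\le v\le\delta$. There are constants $J,\varrho\in\mathbb R$ and $\sigma,b>0$ such that*
$$
\mathcal L_T(x,s;y,t)=\frac{J(t-s)T-\varrho b(y-x)T^{2/3}-N\big(\lfloor vsT+bxT^{2/3}\rfloor,sT;\lfloor vtT+byT^{2/3}\rfloor,tT\big)}{\sigma T^{1/3}}
$$
*satisfies the following as $T\to\infty$.*

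*(a) For each $R$ and all large $T$, $d_R(\mathcal L_T(\cdot,0;\cdot,1),Q_1)\le T^{-c}$.*

*(b) $\mathcal L_T$ converges to the directed landscape in finite-dimensional distributions. In particular, $\mathcal L_T(0,0;0,1)$ converges to the GUE Tracy–Widom law.*

The structure of the fused process enters through the next lemma.

**Lemma 5.2.** *Suppose that at time $0$ the sites $\le a$ are full and the sites $>a'$ are empty. Let $k=a'-a+1$. For each $t$ and all $y$,*
$$
0\le\min_{a\le z\le a'}\big[N(z,0)+N(z,0;y,t)\big]-N(y,t)\le\xi\log_2(2k),
$$
*where $\mathbb P(\xi>r)\le Cke^{-cr^2}$, with $C,c$ depending only on $q$.*

*Proof.* The first inequality is monotonicity. For an interval $I\subset[a,a']$, let $N^I$ start from $\min_{z\in I}[N(z,0)+m(z-\cdot)_+]$. Then $N^{[a,a']}=N$. Split $I$ into left and right halves $I_1,I_2$. By dyadic splitting and a union bound, it suffices to prove a Gaussian tail for $\sup_y(N^{I_1}\wedge N^{I_2}-N^I)$ at time $t$.

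The configurations are ordered: $\eta^{I_1}\le\eta^I\le\eta^{I_2}$. Give class $1$ to the particles of $\eta^{I_1}$, classes $2$ and $3$ to the two differences, and class $4$ to the holes. Then $N^{I_1}(y)-N^I(y)$ counts the $2$'s at sites $\le y$, and $N^{I_2}(y)-N^I(y)$ counts the $3$'s at sites $>y$.

Initially the $3$'s lie to the left of the $2$'s. Rearrange these labels at random with weight $q^{\mathrm{inv}}$, where $\mathrm{inv}$ counts the pairs with a $2$ before a $3$. This lowers $N^I$ and leaves $N^{I_1},N^{I_2}$ unchanged, so it can only increase the quantity to be bounded.

Following [K], write each site as a word of $m$ letters. The dynamics can be described as follows. At an arrow, rearrange the two adjacent sites, with a factor $q$ for each pair in which the smaller letter comes first. Then exchange the two letters at the bond if this moves the smaller one along the arrow. The ranks of these two letters within their sites have the laws of the marks $I,I'$.

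Both operations preserve the following property: given the word with the classes $2$ and $3$ identified, the subword of $2$'s and $3$'s has weight $q^{\mathrm{inv}}$. For the rearrangement, this holds because the weight factorizes. For the exchange of a $2$ and a $3$, it is detailed balance. Other exchanges leave the subword unchanged.

If both counts are at least $r$ at some $y$, then $\mathrm{inv}\ge r^2$. This has probability at most $\sum_{i\ge r^2}\mathsf p(i)q^i\le Ce^{-cr^2}$, where $\mathsf p(i)$ is the number of partitions of $i$. ∎

*Proof of Theorem 5.1.* For an integer $n$, define
$$
G(x,s;y,t)=n^{-1/2}\big[n(t-s)-N(x,ns;y,nt)\big].
$$
We check that Theorem 4.1 applies along any sequence with $n\to\infty$ and $m/\sqrt n\to\infty$. Property (G1) is clear. Let $\Pi_y$ count the right arrows at $y$, and put $B_y(r)=n^{-1/2}(nr-\Pi_y(nr))$.

*Convergence and (G2).* The height $N(y)$ increases only at right arrows, and $N(y+1)\le N(y)$. So $G$ is at least the last passage value across the $B_y$. This gives the lower bound in (G2).

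For an upper bound, let $k=\lceil n^{1/4}\rceil$. Call an arrow *bad* if $I>k$ or $I'\le m-k$. Bad arrows have rate $O(q^k)$. Call the bond $y$ *free* when $\eta(y)\ge k$ and $\eta(y+1)\le m-k$. At a free bond, among the arrows which are not bad, each right arrow produces a jump and no left arrow does. At a bond which is not free,
$$
N(y)\ge N(y-1)-k\qquad\text{or}\qquad N(y)\ge N(y+1)+m-k.
$$

Trace a path backward in time. It stays at a bond while the bond is free, and otherwise moves to the neighbor given by these inequalities. This yields
$$
G(x,s;y,t)\le\max_\pi\Big[\int_s^t d\hat B_{\pi(r)}(r)+3n^{-1/4}|\pi|-mn^{-1/2}\,\mathrm{left}(\pi)\Big].\tag{5.1}
$$
Here $\pi$ runs over nearest neighbor paths from $x$ to $y$, with $|\pi|$ steps, of which $\mathrm{left}(\pi)$ go left. The process $\hat B_y$ is $B_y$ plus $2n^{-1/2}$ times the count of bad arrows.

Fix $\gamma>0$. Let $\Xi_z$ be the supremum of $\sum_i(\hat B_z(b_i)-\hat B_z(a_i)-\gamma)_+$ over families of disjoint intervals $[a_i,b_i]\subset[0,1]$ of length at most $1/M$. It tends to $0$ in probability as $n\to\infty$ and then $M\to\infty$. All its exponential moments are bounded uniformly, because this is true of the number of successive displacements of $B_z$ by $\gamma/4$. So $\mathbb Ee^{\Xi_z}\le e^\gamma$ for large $M$ and $n$.

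A path from $0$ with $j$ steps collects at most $\gamma(j+M+1)+\sum_{|z|\le j}\Xi_z$ during $[0,1]$. By Doob's inequality, this is at most $3\gamma j+\xi$ for all $j$, with $\|\xi\|$ bounded. Inserting this into (5.1), with $\gamma$ small, gives (G2).

On a fixed time interval, the same bound shows that paths with a left step do not contribute to (5.1) in the limit. By Donsker's theorem, $G$ converges to Brownian last passage percolation.

*(G3).* At time $nr$, the step configuration has changed only on an interval whose length is dominated by a Poisson variable of mean $Cnr$. Apply Lemma 5.2 from that time. The error has norm at most $Cn^{-1/2}\log^2(2nt)\le Ct^{1/10}$.

*(G4).* Let $N^*$ be driven by $\omega$ and start from the minimum of $m(x-\cdot)_+$ and the two functions $m(x_\pm-\cdot)_+-\lceil\sqrt n\,b_\pm\rceil$. Let $G^*$ be its rescaling. Let $\xi'$ be the largest oscillation of a $B_z$ over a unit time interval in the two boundary zones. Then $\|\xi'\|\le C\log(2C_0t)$.

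Increments in time of a rescaled height at $z$ are at least those of $B_z$. So on the event in (G4), we have $G'\le G^*+2\xi'$ in the boundary zones at all real times. The same holds everywhere at time $0$. By local monotonicity it holds throughout the strip, once the shift is rounded up to a whole number of particles.

Finally, Lemma 5.2 and monotonicity bound $G^*$ by the maximum in (G4), up to an error of norm $C\log^2(2w+2C_0)$.

*Conclusion.* Given $v$, take $n=\lceil1/v\rceil$ and the speed $nv\in[1,1+\delta]$. Then $m/\sqrt n\ge(2\delta)^{-1/2}$. If no $\delta$ worked, we would obtain a sequence contradicting Theorem 4.1. Rounding the times to multiples of $n$ and the positions to integers changes $N$ by $O(\log^2T)$, outside an event of superpolynomially small probability. This proves (a).

For (b), we use [DZ, Theorem 1.2]. It states that a family of random operators with KPZ fixed point marginals and independent increments, which is monotone and commutes with constants, is given by the directed landscape. Let $\mathcal M$ be a subsequential limit of $\mathcal L_T$ on a countable dense set. Consider the operators $f\mapsto\max_x[f(x)+\mathcal M(x,s;\cdot,t)]$ on finitely supported $f$. They have the right marginals by (a), and independent increments by (G1). They are monotone because (G3) gives the triangle inequality for $\mathcal M$. Hence $\mathcal M$ is the directed landscape. ∎

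### 5.2 Every spin at $q=0$

For $q=0$, label the particles so that $X_k\le X_{k-1}$, and attach the Poisson clocks $\Pi_k$ to the particles. When $\Pi_k$ rings,
$$
X_k\ \mapsto\ \min(X_k+1,\ X_{k-1},\ X_{k-m}-1).\tag{5.2}
$$
Let $X(x,s;y,t)$ be the position of particle $y$ at time $t$, started at time $s$ from the step $X_k=-\lfloor(k-x)/m\rfloor$ for $k\ge x$, with $X_k=+\infty$ for $k<x$.

**Theorem 5.3.** *For every $m\ge1$ there is $\delta>0$ such that, for all $0<v\le\delta$, the conclusions of Theorem 5.1 hold with $X$ in place of $N$.*

*Proof.* Define $G$ from $X$ as above. The update (5.2) is min-plus linear, so (G3) holds with no error.

Moreover, $X$ is the minimum over nondecreasing paths, with steps $1$ and $m$, of the number of clock rings met minus the number of steps of size $m$. Hence $G$ is within $n^{-1/2}(y-x)$ of the last passage value across the $B_k$. This gives (G2) and the convergence, as before.

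The proof of (G4) is unchanged, with $C_0\ge m+2$ and exact linearity in place of Lemma 5.2. Theorem 4.1 and [DZ] then give the result. ∎

**Question.** Does Theorem 5.1 hold for every spin and every speed inside the rarefaction fan?
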